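\documentclass{elsarticle}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\PG}{\mathrm{PG}}
\newcommand{\GF}{\mathrm{GF}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{frontmatter}

\title{The second smallest blocking sets in planes of square order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baer subplanes are the smallest nontrivial blocking sets in projective planes of
square order $n$. We ask how soon the next minimal blocking set can appear when
the plane is arbitrary. For every prime power $r$ we construct one with
$n+\sqrt n+\sqrt[4]{n}+1$ points in a plane of order $n=r^4$, so the known
Desarguesian bounds fail in general. We also prove that no plane of large square
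order contains a smaller one, and we describe the case of equality. The examples
are Baer subplanes that survive a derivation with one pencil of lines broken up.
\end{abstract}

\end{frontmatter}

\section{Introduction}

A \emph{blocking set} in a projective plane is a set of points meeting every
line. It is \emph{nontrivial} if it contains no line, and \emph{minimal} if no
proper subset is a blocking set. Equivalently, a blocking set is minimal if each
of its points is on a \emph{tangent}, a line meeting the set in that point only.
A \emph{Baer subplane} of a plane of order $n$ is a subplane of order $\sqrt n$.
The following theorem holds in every finite plane.

\begin{theorem}[Bruen, \cite{Br1,Br2}]\label{bruen}
A nontrivial blocking set in a projective plane of order $n$ has at least
$n+\sqrt n+1$ points, with equality if and only if it is a Baer subplane.
\end{theorem}

The question of the next possible size goes back to Bruen and Thas \cite{BT}, who
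excluded minimal blocking sets of size $n+\sqrt n+2$ in planes of square order
$n>4$. In Desarguesian planes the gap is much wider. Ball and Blokhuis \cite{BB}
proved that a nontrivial blocking set of $\PG(2,n)$, $n>16$ a square, has at least
$n+2\sqrt n+1$ points unless it contains a Baer subplane. Blokhuis, Storme and
Sz\H onyi \cite{BSS} replaced $2\sqrt n$ by a constant times $n^{2/3}$, and for
$n=p^2$, $p$ prime, Sz\H onyi \cite{Sz} obtained the bound $3(n+1)/2$. These
proofs use polynomials over the coordinate field.

Much less is known about arbitrary planes. We refer to Bierbrauer \cite{Bi} and
Kitto \cite{Ki} for blocking sets of R\'edei type, and to H\'eger and Nagy
\cite{HN} for the related problem on dominating sets. To our knowledge, the
published results for all planes of square order give only a gap of bounded
length. On the side of constructions, the closest work is that of De Beule,
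H\'eger, Sz\H onyi and Van de Voorde \cite{DHSV}. They followed a Baer subplane of
$\PG(2,q^2)$ through a derivation, and found a minimal blocking set of size
$q^2+2q+2$ in the Hall plane. This is just above the bound of Ball and Blokhuis.

In this paper we show that the gap for arbitrary planes of square order is
$\sqrt[4]{n}$. For large square $n$, a minimal blocking set other than a line or a
Baer subplane has at least
\[
n+\sqrt n+\sqrt[4]{n}+1
\]
points, and equality forces a very special structure (Theorem \ref{main}). The
bound is attained whenever $n$ is the fourth power of a prime power (Theorem
\ref{additive}). Moreover, for every prime power $q\ge5$ the bound of Ball and
Blokhuis fails in some plane of order $q^2$ (Theorems \ref{additive} and
\ref{triangle}).

The idea of deriving a plane that contains a Baer subplane comes from \cite{DHSV},
but we start from non-Desarguesian planes. They are described in the next section.
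After collecting some standard facts, we give the examples in Section
\ref{sec:inherited}. The last three sections contain the proof of the lower bound,
which uses only counting.

Throughout the paper $n=q^2$ is the order of the plane. In Sections
\ref{sec:planes} and \ref{sec:inherited} the number $q$ is a prime power, and
elsewhere it need not be.

\section{The derived planes}\label{sec:planes}

Let $V$ be a $2$-dimensional vector space over $K=\GF(q)$. Call a map
$T\colon V\to V$ \emph{transversal} if $x-x'$ and $T(x)-T(x')$ are linearly
independent whenever $x\ne x'$. Such a map is bijective, and its inverse is
transversal too. The points of the incidence structure $\mathcal A(T)$ are the
pairs $(x,y)\in V\times V$. Its `old lines' have the equations
\[
y=m_1x+m_2T(x)+c,\qquad m_1,m_2\in K,\quad m_2\ne0,\quad c\in V,
\]
and its `new lines' are the sets $(a+U)\times(c+U)$, where $a,c\in V$ and $U$ is a
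$1$-dimensional subspace of $V$.

If we allow $m_2=0$ and take the lines $x=a$ instead of the new lines, we get a
dual translation plane. Passing from it to $\mathcal A(T)$ is Ostrom's derivation
\cite{Os}. We include the short verification.

\begin{proposition}\label{plane}
$\mathcal A(T)$ is an affine plane of order $q^2$. Its parallel classes correspond
to the pairs $(m_1,m_2)$ with $m_2\neq0$ and to the $1$-dimensional subspaces $U$.
\end{proposition}

\begin{proof}
There are $q^4$ points, and each line has $q^2$ of them. Take distinct points
$(x,y)$ and $(x',y')$. If $x-x'$ and $y-y'$ are dependent, then they span a unique
$U$, so the points are on exactly one new line. They are on no old line, since $T$
is transversal. If $x-x'$ and $y-y'$ are independent, then the points are on no
new line. In this case
\[
y-y'=m_1(x-x')+m_2(T(x)-T(x'))
\]
has a unique solution, and $m_2\ne 0$, so they are on exactly one old line.
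Finally, the lines with a given $(m_1,m_2)$ or a given $U$ partition the points.
\end{proof}

We need transversal maps for which the preimage of a subspace determines few
directions in $V$. The first family comes from the semifields of Hughes and
Kleinfeld \cite{HK}.

\begin{lemma}\label{map1}
Let $q=r^h$, with $r$ a prime power and $h\ge2$, and let $V=K^2$. There are an
additive transversal map $T$ and a $1$-dimensional subspace $U$ such that
$T^{-1}(U)=\{(z,z^r): z\in K\}$.
\end{lemma}

\begin{proof}
The function $z^{r+1}-z$ vanishes at $0$ and $1$, so it misses some value
$f\in K$. Consider the additive map
\[
R(x_1,x_2)=(x_1+fx_2^r,\ x_2+x_1^r-x_2^r).
\]
The determinant of $x$ and $R(x)$ is $x_1^{r+1}-x_1x_2^r-fx_2^{r+1}$, which is
nonzero for $x\neq0$. Hence $R$ is transversal. Take $T=R^{-1}$ and
$U=K\times\{0\}$.
\end{proof}

The second family is obtained by replacing a nest of $q-1$ reguli in a regular
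spread, a construction of Baker and Ebert \cite{BE}. We check what we need
directly.

\begin{lemma}\label{map2}
Let $q\ge5$ be odd, and let $K^{\Box}$ be the set of nonzero squares of $K$. There
are a transversal map $T$, a $1$-dimensional subspace $U$ and independent vectors
$a,a'$ such that $T^{-1}(U)=\{0\}\cup K^{\Box}a\cup K^{\Box}a'$.
\end{lemma}

\begin{proof}
Let $V=\GF(q^2)$, $\bar z=z^q$ and $N(z)=z\bar z$. The $K$-linear map
$z\mapsto\alpha z+\beta\bar z$ is singular if and only if $N(\alpha)=N(\beta)$.
Denote by $\chi$ the quadratic character of $K^*$, and by $\psi$ that of the cyclic
group of elements of norm $1$. Put $\rho=1/(1-c^2)$ for some
$c\in K\setminus\{0,\pm1\}$, so that $\rho(\rho-1)\in K^\Box$, and fix $\gamma$
with $N(\gamma)=\rho$. Consider the $(q^2-1)/2$ maps
\[
M_{\tau,u}(z)=\tau(z+\gamma u\bar z),\qquad \tau\in K^*,\quad N(u)=1,\quad
\psi(u)=\chi(\tau).
\]

Suppose that the difference of two distinct maps $M_{\tau,u}$ and $M_{\tau',u'}$ is
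singular. With $g=u/u'$ this means
\[
(\rho-1)(\tau-\tau')^2=\rho\tau\tau'(g+g^{-1}-2).
\]
Here $g\ne1$, so neither side is zero, and
$\chi(g+g^{-1}-2)=\chi(\tau\tau')=\psi(g)$. On the other hand, $g=\omega^2$ for
some $\omega\in V$, and $N(\omega)=\psi(g)$. The element
$\delta=\omega-\omega^{-1}$ satisfies $\delta^2=g+g^{-1}-2$ and
$\bar\delta=-\psi(g)\delta$. This gives $\chi(g+g^{-1}-2)=-\psi(g)$, a
contradiction.

The difference of $z\mapsto mz$ and $M_{\tau,u}$ is singular if and only if
$N(m-\tau)=\rho\tau^2$. For each $\tau\in K^*$ there are $q+1$ such $m$, all
nonzero. Let $E$ be the set of all $m$ arising in this way. Write
$m=m_0+m_1\iota$, where $m_0,m_1\in K$ and $\iota^2$ is a non-square of $K$. As an
equation in $\tau$, the condition has discriminant
$4(\rho m_0^2-(\rho-1)\iota^2m_1^2)$, which is nonzero for $m\neq0$. So each
$m\in E$ arises from exactly two values of $\tau$, and $|E|=(q^2-1)/2$.

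Let $\mathcal M$ consist of the maps $M_{\tau,u}$ and the maps $z\mapsto mz$ with
$m\notin E$. It has $q^2$ elements, including $0$, and their differences are
nonsingular. Hence evaluation at a nonzero vector is a bijection
$\mathcal M\to V$. Note that $\mathcal M$ is closed under multiplication by
$K^\Box$. Fix $M=M_{1,1}$ and a non-square $\nu\in K$, so that
$\nu M\notin\mathcal M$, and let $M'\in\mathcal M$ satisfy $M'(1)=\nu M(1)$. Then
$M^{-1}M'$ is not a scalar, so some $z_0\neq0$ is not an eigenvector of it. As $1$
is an eigenvector, $z_0$ and $1$ are independent. Therefore
\[
T(H(z_0))=H(1),\qquad H\in\mathcal M,
\]
defines a transversal map. The assertion holds with $U=K\cdot M(1)$, $a=M(z_0)$
and $a'=M'(z_0)$.
\end{proof}

\section{Useful facts about blocking sets}

A set of affine points \emph{determines} the infinite point of every line joining
two of its points. The following well-known construction gives the blocking sets
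of \emph{R\'edei type}.

\begin{lemma}\label{redei}
Let $B$ be a set of $n$ points in an affine plane of order $n$, and let $D$ be the
set of directions determined by $B$. If $|D|\le n$, then $B\cup D$ is a minimal
blocking set of the projective closure.
\end{lemma}

\begin{proof}
The $n$ affine lines through an undetermined direction meet $B$ once each. So all
lines are blocked, and every point of $B$ is on a tangent. Among the $n$ affine
lines through a point of $D$, one meets $B$ at least twice, and hence another
misses $B$.
\end{proof}

Now let $S$ be a nontrivial blocking set of size $n+s+1$ in a plane of order $n$.
The \emph{weight} of a line $\ell$ is $w(\ell)=|\ell\cap S|-1\geq 0$. The lines
through a point of $S$ have total weight $n+s$, and the lines through any other
point have total weight $s$. In particular $w(\ell)\le s$ for all $\ell$, and we
have the following.

\begin{lemma}\label{outside}
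Let $\ell$ be a line of weight $a$. The other lines through any point of
$\ell\setminus S$ have total weight $s-a$. Hence the lines meeting $\ell$ outside
$S$ have weight at most $s-a$ each, and total weight $(n-a)(s-a)$.
\end{lemma}

Counting the points and the pairs of points of $S$ on all lines, as in
\cite{Br2}, gives the standard equations
\begin{equation}\label{standard}
\sum w=n+s+ns,\qquad \sum w^2=n^2+ns+s^2,\qquad \sum w(s-w)=n(s^2-n).
\end{equation}

\section{Inherited blocking sets}\label{sec:inherited}

Let $T$ be transversal, let $U$ be a $1$-dimensional subspace of $V$, and put
$A=T^{-1}(U)$. Before derivation, $A\times U$ is an affine Baer subplane. In
$\mathcal A(T)$ its lines $A\times\{y\}$ may break up, and the number of directions
this creates can be read off from $A$.

\begin{proposition}\label{lift}
Suppose that the differences of distinct elements of $A$ span exactly $d$ different
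$1$-dimensional subspaces of $V$. Then the projective closure of $\mathcal A(T)$
has a minimal blocking set of R\'edei type with $q^2+q+d$ points.
\end{proposition}

\begin{proof}
Take distinct points $(x,y)$ and $(x',y')$ of $B=A\times U$. If $x\ne x'$ and
$y\ne y'$, then $y-y'=m_2(T(x)-T(x'))$ for some $m_2\in K^*$. These pairs determine
exactly the $q-1$ directions $(0,m_2)$. Pairs with $x=x'$ determine the direction
$U$. Pairs with $y=y'$ determine the $d$ directions $\langle x-x'\rangle$, and these
differ from $U$ because $T$ is transversal. So $B$ determines $q+d\le 2q$
directions, and Lemma \ref{redei} applies.
\end{proof}

For $d>1$ such a set is neither a line nor a Baer subplane, and being minimal it
contains neither.

\begin{theorem}\label{additive}
Let $q=r^h$, with $r$ a prime power and $h\ge2$. Some translation plane of order
$q^2$ has a minimal blocking set of size $q^2+q+(q-1)/(r-1)$. In particular, some
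translation plane of order $r^4$ has a minimal blocking set of size
$r^4+r^2+r+1$.
\end{theorem}

\begin{proof}
Use the map of Lemma \ref{map1}. As it is additive, $\mathcal A(T)$ is a
translation plane. The differences of $A$ have the slopes $z^{r-1}$, $z\in K^*$, so
$d=(q-1)/(r-1)$.
\end{proof}

\begin{theorem}\label{triangle}
Let $q\geq5$ be an odd prime power. Some projective plane of order $q^2$ has a
minimal blocking set of size $q^2+3(q+1)/2$.
\end{theorem}

\begin{proof}
Use the map of Lemma \ref{map2}. The differences of $A$ span $\langle a\rangle$,
$\langle a'\rangle$ and the subspaces $\langle a-ca'\rangle$ with $c\in K^\Box$. So
$d=(q+3)/2$.
\end{proof}

All these sizes are smaller than $q^2+2q+1$.

\section{Long and short lines}\label{sec:long}

We turn to the lower bound. From now until the end of the proof of Theorem
\ref{main}, $S$ is a nontrivial minimal blocking set in an arbitrary plane of order
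$n=q^2$, and
\[
|S|=q^2+q+1+e,\qquad s=q+e,\qquad 1\le e\le\sqrt q.
\]
We assume that $q$ is large. The symbols $O$ and $o$ refer to $q\to\infty$, and are
uniform in the plane, in $S$ and in $e$.

\begin{lemma}\label{gap}
Every line has weight less than $3e$ or greater than $s-3e$.
\end{lemma}

\begin{proof}
Let $\ell$ have weight $a$. The lines meeting $\ell$ outside $S$ satisfy
$s-w\ge a$. By Lemma \ref{outside} and \eqref{standard},
\[
a(n-a)(s-a)\le n(2qe+e^2).
\]
So $a(s-a)\le(2+o(1))qe$, whereas $3e(s-3e)=(3-o(1))qe$.
\end{proof}

Accordingly we call a line \emph{short} or \emph{long}; tangents are short. Two long
lines meet in a point of $S$, since their weights add up to more than $s$. We
compare the long lines with the lines of a plane of order $q$. The \emph{excess} of
a long line is $y(\ell)=w(\ell)-q$, so $-2e<y(\ell)\le e$. A long line of excess $0$
is \emph{regular}. Let $b$ be the number of long lines, and $r_P$ the number of long
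lines through $P\in S$. Put
\[
t=q^2+q+1-b,\qquad t_P=q+1-r_P,\qquad Y=\sum_{\ell}y(\ell),\qquad
Y_P=\sum_{\ell\ni P}y(\ell),
\]
and
\[
W=\sum_{m\text{ short}}w(m),\qquad \Delta=\sum_{m\text{ short}}w(m)(e-w(m)).
\]
Sums involving $y$ run over long lines, and sums over $P$ run over points of $S$.

\begin{lemma}\label{identities}
For every long line $\ell$,
\begin{equation}\label{line}
\sum_{P\in\ell}t_P=t+qy(\ell).
\end{equation}
Furthermore
\begin{align}
W&=e(n+1)+tq-Y,\label{W}\\
\sum t_P&=(q+1)(t+e)-Y,\label{first}\\
\sum t_P^2&=(q+1)^2e+t(q+t)-(2q+1)Y,\label{second}
\end{align}
and
\begin{equation}\label{key}
(t-q)q(q-e)+q^2(q-e^2)+\Delta+\sum y(e-y)=2q(Y-e).
\end{equation}
\end{lemma}

\begin{proof}
Every other long line meets $\ell$ in $S$, so $\sum_{P\in\ell}(r_P-1)=b-1$. This is
\eqref{line}. The long lines have total weight $bq+Y$, and \eqref{W} follows from
\eqref{standard}. Counting flags gives $\sum r_P=b(q+1)+Y$, which is \eqref{first}.
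Summing \eqref{line} over $\ell$ gives $\sum t_Pr_P=bt+qY$, and together with
\eqref{first} this yields \eqref{second}.

Finally we evaluate $\sum w(w-e)$ over all lines. By \eqref{standard} it equals
\[
(q^2+q+1)q(q-e)-e(e-1)q^2+2qe.
\]
Splitting it into long and short lines gives
\[
bq(q-e)+2qY-\sum y(e-y)-\Delta.
\]
Comparing the two expressions proves \eqref{key}.
\end{proof}

Our goal is to show that every term of \eqref{key} vanishes. We begin with rough
estimates.

\begin{proposition}\label{rough}
The following hold.
\begin{enumerate}[(a)]
\item $0\le t\le(1+o(1))e^2$, and $0\le t_P\le t$ for all $P\in S$.
\item At most one long line has negative excess. If there is one, then its excess
is $-1$ and $t\ge q$.
\item Short lines have weight at most $e$. In particular $\Delta\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The last equation of \eqref{standard} gives
$(q-2e)\bigl(W+\sum(e-y)\bigr)\le n(2qe+e^2)$, so
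\begin{equation}\label{WD}
W+be-Y\le(2+o(1))en.
\end{equation}
In particular $W=O(en)$. So the long lines have total weight $q^3+O(en)$, and each
has weight $q+O(e)$. Hence $b=n+O(eq)$ and $t=O(eq)$. Since the left side of
\eqref{second} is nonnegative, $Y\le O(qe^2)=o(en)$. Now \eqref{WD} improves to
$W\le(1+o(1))en$.

By Lemma \ref{outside}, $(n-s)(e-y(\ell))\le W$ for each long line $\ell$, so
$y(\ell)\geq-o(e)$. We have $r_P\le(n+s)/(q-2e)\le2q$. Thus a short line meets at
most $6eq$ long lines in $S$, and it meets the remaining ones, which are more than
one, outside $S$. By Lemma \ref{outside} its weight is at most $(1+o(1))e$. It
follows that
\[
\Delta+\sum y(e-y)\ge-o(e^2n).
\]
Suppose that $t>0$. Then \eqref{key} and \eqref{second} give
\begin{align*}
tq(q-e)&\le e(e-1)q^2+2qY+o(e^2n)\\
&\le e(e-1)q^2+(q+1)^2e+t(q+t)+o(e^2n).
\end{align*}
As $t(q+t)=o(tq^2)$, we get $t\le(1+o(1))e^2\le(1+o(1))q$.

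If $P\in S$ is not on the long line $\ell$, then the long lines through $P$ meet
$\ell$ in distinct points of $S$, so $t_P\ge-y(\ell)$. Suppose that two lines $\ell$
and $\ell'$ have negative excess. Then $t_P\ge1$ for all points $P$ of
$\ell'\cap S$ except the common point. That point is missed by some long line, so it
has $t_P\ge-e$. By \eqref{line}, $t-q\ge w(\ell')-e\ge q-3e$, contradicting the
bound on $t$. So at most one line has negative excess. Every short line therefore
meets a line of weight at least $q$ outside $S$, and (c) follows.

If $r_P\ge q+2$, then the lines through $P$ have total weight at least
$(q+2)q-2e>n+s$, which is impossible. So $t_P\ge0$. Now \eqref{line} gives
$t\ge-qy(\ell)$ for every long line, and this completes (b).

Finally, take a tangent at $P$. The $b-r_P$ long lines missing $P$ meet it in
distinct points outside $S$. Hence $b-r_P\le n$, that is, $t_P\le t$.
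\end{proof}

Minimality was used only in the last paragraph. With the notation $j=q+1-t$, that
step says that
\begin{equation}\label{tangent}
r_P\ge j\quad\text{for all }P\in S.
\end{equation}
Next we bound the total excess. Put $Y_2=\sum y^2$, and note that $Y_2\ge Y\ge-1$.

\begin{lemma}\label{excess}
We have $Y\le(\frac13+o(1))qe$. If $Y>0$, then
\begin{equation}\label{variance}
\sum(Y_P-Y/q)^2\le(q+e)Y_2.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Y>0$. Any two long lines have exactly one common point in $S$,
so
\[
\sum Y_P=(q+1)Y+Y_2,\qquad \sum Y_P^2=Y^2+\sum y^2(q+y).
\]
Hence the left side of \eqref{variance} equals
\[
\sum y^2(q+y)-\frac{(q-e-1)Y^2}{q^2}-\frac{2YY_2}{q},
\]
and \eqref{variance} follows. By \eqref{line} we have $\sum t_PY_P=tY+qY_2$. Using
\eqref{first} we obtain
\[
\sum t_P(Y_P-Y/q)=qY_2-\frac{t+(q+1)e}{q}\,Y+\frac{Y^2}{q}\ge(1-o(1))qY_2.
\]
The Cauchy--Schwarz inequality now gives
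$\sum t_P^2\ge(1-o(1))qY_2\ge(1-o(1))qY$. Since $t(q+t)=O(e^2q)=o(eq^2)$, equation
\eqref{second} yields $(3-o(1))qY\le(1+o(1))q^2e$.
\end{proof}

In particular, all but $O(qe)$ long lines are regular, so there are $n-O(qe)$
regular lines.

\section{Points on $q+1$ long lines}

Call $Q\in S$ \emph{full} if $t_Q=0$. For a full point $Q$, let $Z(Q)$ be the set of
points of $S\setminus\{Q\}$ joined to $Q$ by a short line. The following counts are
familiar from the theory of linear spaces with few lines, see \cite{Me}.

\begin{lemma}\label{full}
\begin{enumerate}[(a)]
\item A regular line contains at most $t$ points of $S$ that are not full, and
hence at least $j$ full points.
\item If $Q$ is full, then $|Z(Q)|=e-Y_Q$, and every long line $\ell$ not through
$Q$ contains exactly $y(\ell)$ points of $Z(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{line}. The long lines through $Q$ cover $q(q+1)+Y_Q$
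points of $S\setminus\{Q\}$, and exactly $q+1$ of these are on $\ell$. This gives
(b).
\end{proof}

\begin{lemma}\label{fixed}
Suppose that $t\le q-e$. Then $Z=Z(Q)$ is the same set for all full points $Q$. It
has $e$ points, and every long line $\ell$ contains exactly $y(\ell)$ of them.
Moreover $Y_Q=0$ for all full points $Q$, and $t>q/2$.
\end{lemma}

\begin{proof}
Here $j\ge e+1\geq2$, and no line has negative excess. By Lemma \ref{full}(a), full
points exist, and every long line misses at least one of them.

Let $Q$ and $Q'$ be full, and let $P\in Z(Q)$. Each long line through $P$ misses $Q$
and meets $Z(Q)$, so it has positive excess. By \eqref{tangent},
$Y_P\ge r_P>e$, whereas $Y_{Q'}\le e$. So $P\ne Q'$. Suppose that $PQ'$ is long.
Then $Y_{Q'}\ge1$ and $|Z(Q')|\le e-1$. But there are at least $e$ other long lines
through $P$, and they contain distinct points of $Z(Q')$. This contradiction shows
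that $P\in Z(Q')$. Hence $Z(Q)=Z(Q')=Z$.

Applying Lemma \ref{full}(b) to a full point off $\ell$, we see that
$|\ell\cap Z|=y(\ell)$ for every long line $\ell$. The long lines through a full
point $Q$ miss $Z$, so $Y_Q=0$ and $|Z|=e$.

Finally, let $P\in Z$. The long lines through $P$ contain no full point, and they
meet a regular line in $r_P$ distinct points. So $q+1-t\le r_P\le t$.
\end{proof}

\begin{proposition}\label{tlarge}
We have $t>q-e$.
\end{proposition}

\begin{proof}
Suppose not, and let $Z$ be as in Lemma \ref{fixed}. Since $t>q/2$, Proposition
\ref{rough}(a) shows that $e\to\infty$. Counting the points and the pairs of points
of $Z$ on long lines, we get
\[
Y=\sum_{P\in Z}r_P\ge ej>e^2,\qquad Y_2-Y=\sum y(y-1)\le e(e-1).
\]
So $Y_2\le2Y$. The lines with $y\ge2$ contribute at most $e(e-1)$ to $Y$, and
therefore some line $\ell$ has excess $1$.

Let $\lambda$ be the number of full points. Counting them on regular lines gives
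$\lambda\ge(q-O(e))j$. Each of them contributes $Y^2/q^2$ to \eqref{variance}, so
$\lambda Y=O(q^3)$. Thus $ej^2=O(q^2)$, and $j=o(q)$.

The line joining a full point $Q$ to a point $P\in Z$ meets $S$ only in $Q$ and in
points of $Z$. So it has weight $1$, unless it contains two points of $Z$. The
latter happens for at most $e(e-1)$ pairs $(Q,P)$. Hence at least $e\lambda-e^2$
lines have weight $1$.

By Lemma \ref{outside} applied to $\ell$, the lines of weight at most $e-1$ have
total weight at least $(n-q-1)(e-1)$. Each such line contributes at least its weight
to $\Delta$, and a line of weight $1$ contributes $e-2$ more. Using $e^2\le q$ and
$j=o(q)$, we obtain
\[
\Delta\ge(n-q-1)(e-1)+(e-2)(e\lambda-e^2)\ge en+e^2qj-o(en).
\]
Since $(t-q)q(q-e)\ge-jq^2$, the left side of \eqref{key} is at least
\[
q(q-j)(q-e^2)+(1-o(1))en\ge(1-o(1))en.
\]
By Lemma \ref{excess} the right side is at most $(\frac23+o(1))en$, a contradiction.
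\end{proof}

\section{The second smallest blocking sets}

By Propositions \ref{tlarge} and \ref{rough}(a), we now know that
$e=(1-o(1))\sqrt q$. By Proposition \ref{rough}(b), $\sum y(e-y)\ge-(e+1)$. So
\eqref{key} and Lemma \ref{excess} give
\begin{equation}\label{bounds}
\Delta\le(\tfrac53+o(1))en,\qquad q-e<t\le q+(\tfrac23+o(1))e.
\end{equation}
These bounds leave room for only one line of positive excess.

\begin{lemma}\label{middle}
No long line has $1\le y\le e-2$.
\end{lemma}

\begin{proof}
Let $\ell$ be such a line, with excess $y$. We show that $\Delta\ge(2-o(1))en$,
contrary to \eqref{bounds}. The lines meeting $\ell$ outside $S$ satisfy
$e-w\ge y$, so Lemma \ref{outside} gives $\Delta\ge(n-s)y(e-y)$. This suffices when
$2\le y\le e-2$.

Let $y=1$. By \eqref{W} we have $W=en+O(n)$, so the short lines meeting $\ell$ in
$S$ have total weight $O(n)$. They include all lines of weight $e$. Hence there are
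$O(n/e)$ lines of weight $e$, and these cover $o(n^2)$ points. The regular lines
cover $(1-o(1))n^2$ points outside $S$. So $(1-o(1))n^2$ points $X\notin S$ are on a
regular line and on no line of weight $e$. The short lines through such an $X$ have
total weight $e$, and each has weight at most $e-1$. Therefore
\[
\sum_{m\ni X,\ m\text{ short}}w(m)(e-w(m))\ge e^2-(e-1)^2-1=2(e-1).
\]
Summing over these points $X$ counts each line at most $n+1$ times, so
$\Delta\ge(2-o(1))en$.
\end{proof}

\begin{lemma}\label{one}
At most one long line has positive excess.
\end{lemma}

\begin{proof}
Suppose that there are two. By Lemma \ref{middle} both have excess at least $e-1$.

Assume first that there is a full point $Q$, and that $k$ of the two lines pass
through it. By Lemma \ref{full}(b), $|Z(Q)|\le e+1-k(e-1)$. On the other hand,
$Z(Q)$ has at least $2e-3$, $e-1$ or $0$ points for $k=0,1,2$, respectively. Each
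case is impossible for $e>4$.

So $t_P-1\ge0$ for all $P\in S$. By \eqref{first} and \eqref{bounds},
\[
\sum(t_P-1)=(q+1)(t-q)+qe-Y-1\le(\tfrac53+o(1))qe.
\]
By \eqref{line}, each of the two lines contributes $(1-o(1))qe$ to this sum, while
their common point contributes at most $q$. This is again a contradiction.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $\Pi$ be a
projective plane of square order $n\ge n_0$, and let $S$ be a minimal blocking set
of $\Pi$ that is neither a line nor a Baer subplane. Then
\[
|S|\ge n+\sqrt n+\sqrt[4]{n}+1.
\]
If equality holds, then $n=r^4$ for an integer $r$, and the following hold.
\begin{enumerate}[(i)]
\item One line $L$ meets $S$ in $r^2+r+1$ points, so $S$ is of R\'edei type. Every
other line meets $S$ in $1$, $r+1$ or $r^2+1$ points.
\item The $(r^2+1)$-secants induce on $S\setminus L$ an affine plane of order $r^2$
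with one parallel class removed.
\item There are $r+1$ points of $L\cap S$ which, together with any member of the
removed class, form a subplane of $\Pi$ of order $r$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $|S|\le n+\sqrt n+\sqrt[4]{n}+1$. By Theorem \ref{bruen} we are in the
situation of Section \ref{sec:long}. Lemma \ref{one} gives $Y\le e$. If some line had
negative excess, then $t\ge q$ and $Y\le e-1$. The left side of \eqref{key} would be
at least $-(e+1)$ and the right side at most $-2q$. So no line has negative excess.
The last three terms on the left of \eqref{key} are therefore nonnegative, and
$t\le q$.

Suppose that $t<q$, so that $j\ge2$. A regular line contains two full points, and
one of them, say $Q$, is on no line of positive excess. Then $Z(Q)$ has $e$ points.
By Lemmas \ref{full}(b) and \ref{one}, each of these is on at most one long line.
This contradicts \eqref{tangent}.

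Hence $t=q$, and all terms of \eqref{key} vanish:
\[
e^2=q,\qquad\Delta=0,\qquad Y=e.
\]
So equality holds in the bound, with $r=e$. One line $L$ has excess $e$, the other
$n$ long lines are regular, and short lines have weight $0$ or $e$. This proves (i).
Note that $|S\setminus L|=n$. Since $w(L)=s$, every line of positive weight meets
$L$ in $S$.

Suppose that $Q\notin L$ is full. Then $Z(Q)$ consists of $e$ points of $L$. A line
joining $Q$ to one of them has weight $e$, so it contains all of them. This is
impossible, as $e\geq2$. Thus $t_P\ge1$ on $S\setminus L$. By \eqref{line}, a
regular line has $t_P=1$ at each of its $q$ points in $S\setminus L$, and it meets
$L$ in a full point. By \eqref{tangent}, every point of $S\setminus L$ is on a
regular line, and hence on exactly $q$ of them. A full point of $L$ is on $q$
regular lines, and these partition $S\setminus L$. So the $n$ regular lines form $q$
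parallel classes on $S\setminus L$.

Let $P\in S\setminus L$, and let $\ell$ be a regular line missing $P$. One regular
line through $P$ meets $\ell$ on $L$, and the other $q-1$ meet it in $S\setminus L$.
So exactly one point of $(\ell\cap S)\setminus L$ is joined to $P$ by a short line.
It follows that being equal or joined by a short line is an equivalence relation on
$S\setminus L$, with classes of size $q$. Each class meets each regular line once,
and (ii) follows.

Let $C$ be one of these classes. The line joining two points of $C$ has exactly $e$
points in $S\setminus L$, all of them in $C$. Since $|C|=e^2$, these lines make $C$
an affine plane of order $e$. No short line of positive weight passes through a full
point $Q\in L$, because $|Z(Q)|=e-Y_Q=0$. So the lines of $C$ meet $L$ in the $e+1$
points of $L\cap S$ that are not full, and each point of $C$ is joined in this way
to all of them. This proves (iii).
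\end{proof}

The constant $n_0$ is effective, but we have not computed it. Combining Theorem
\ref{main} with Theorem \ref{additive} and Lemma \ref{redei}, we get the exact
answer for fourth powers.

\begin{corollary}
Let $n\ge n_0$ be a square.
\begin{enumerate}[(a)]
\item In any projective plane of order $n$, a nontrivial blocking set with fewer
than $n+\sqrt n+\sqrt[4]{n}+1$ points contains a Baer subplane.
\item In any affine plane of order $n$, a set of $n$ points determining fewer than
$\sqrt n+\sqrt[4]{n}+1$ directions is a line or an affine Baer subplane.
\end{enumerate}
Both bounds are sharp when $n$ is the fourth power of a prime power.
\end{corollary}

For other square orders we do not know the exact value. The two estimates are
furthest apart when $\sqrt n$ is an odd prime.

\begin{question}
Let $p$ be a large prime. Is there a plane of order $p^2$ containing a minimal
blocking set $S$ with $p^2+p+1<|S|<p^2+3(p+1)/2$?
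\end{question}

\end{document}
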